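\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin=1.2in]{geometry}

\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{conj}[prop]{Conjecture}

\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\del}{\partial}
\newcommand{\delb}{\bar{\partial}}
\newcommand{\gw}{\omega}
\newcommand{\ga}{\alpha}
\newcommand{\gb}{\beta}
\newcommand{\eps}{\epsilon}
\newcommand{\CC}{\mathcal C}
\newcommand{\EE}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nm}[2]{\left\| #1 \right\|_{#2}}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title[Regularity of minimizing movement solutions of Calabi flow]{Regularity and convergence of minimizing movement solutions of Calabi flow}
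\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the $K$-energy minimizing movements constructed by Streets. On any compact K\"ahler surface, and for any initial condition, we show that they are smooth solutions of Calabi flow away from a closed set of times of Hausdorff dimension zero. If the class contains an extremal metric, they are smooth for all large times and converge to it modulo automorphisms. In the constant scalar curvature case they converge exponentially. These results fail on every manifold of dimension at least three, where a generic minimizing movement is unbounded at every time.
\end{abstract}


\maketitle

\section{Introduction}

Throughout, $(M^{2n},\gw,J)$ is a compact connected K\"ahler manifold of complex dimension $n$, and $\HH$ is the set of $\phi\in C^\infty(M)$ with $\gw_\phi:=\gw+\sqrt{-1}\del\delb\phi>0$. We write $s_\phi$ for the scalar curvature of $\gw_\phi$ and $\bar s$ for its average. The \emph{Calabi flow} \cite{Calabi} is the equation
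\begin{align}\label{Cflow}
\frac{\del}{\del t}\phi=s_\phi-\bar s.
\end{align}
On Riemann surfaces its solutions are global and convergent by work of Chru\'sciel \cite{Chr}. In general, Chen and He \cite{ChenHe} proved short time existence, and stability near a metric of constant scalar curvature (cscK). The subject has been guided by two conjectures.

\begin{conj}\label{existconj} (Calabi, Chen) Every solution of \eqref{Cflow} with smooth initial data remains smooth for all time.
\end{conj}

\begin{conj}\label{convconj} (Donaldson \cite{Don}) If $[\gw]$ contains a cscK metric, then every solution of \eqref{Cflow} is global and converges to such a metric.
\end{conj}

A recent example on $\mathbb{CP}^{10}$ \cite{OpenAI} contradicts both statements. On complex surfaces they remain open, and the known general results are conditional. A smooth solution extends past a finite time if its scalar curvature is bounded in $L^p$ for some $p>2$ (Li--Zhang--Zheng \cite{LZZ}, building on Chen--Cheng \cite{CC}), or if its Sobolev constants are bounded (Li--Wang--Zheng \cite{LWZ2}). In a cscK class it is global if its initial Calabi energy is small (Li--Wang \cite{LW}). In an extremal class it converges if it is global (Li--Wang--Zheng \cite{LWZ1}).

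Streets \cite{Streets1} proved that a weak solution, the \emph{$K$-energy minimizing movement}, always exists for all time. It is a path in the completion of $\HH$ for the Mabuchi distance, and it agrees with the smooth solution while the latter exists \cite{Streets2}. Darvas \cite{Dar17} identified this completion with the finite energy class $\EE^2$. Berman--Darvas--Lu \cite{BDL,BDL2} showed that minimizing movements have finite entropy at positive times, and that in a cscK class they converge to a cscK potential in the weaker distance $d_1$. They also proposed the following (see also \cite[Conjecture 3.5]{ChenP}).

\begin{conj}\label{smoothconj} A minimizing movement starting at any point of $\EE^2$ is smooth for $t>0$.
\end{conj}

The purpose of this paper is to show that minimizing movements gain regularity, for every initial condition, exactly when $n\leq 2$. The \emph{singular set} $\Sigma$ of a minimizing movement $\phi$ is the set of times in $(0,\infty)$ near which $\phi$ is not a smooth solution of \eqref{Cflow}. It is closed in $(0,\infty)$. Our first result has no hypothesis on the surface, the class or the initial condition.

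\begin{thm}\label{regthm} Let $(M^4,\gw,J)$ be a compact K\"ahler surface, and let $\phi$ be the minimizing movement with initial condition $\phi_0\in\EE^2$. Then $\phi_t$ is H\"older continuous on $M$ for every $t>0$, and $\Sigma$ has Hausdorff dimension zero. In particular $\phi$ is a smooth solution of Calabi flow on an open dense set of times of full measure.
\end{thm}

The second result proves Conjecture \ref{convconj} on surfaces, with the flow understood as a minimizing movement on a bounded initial interval.

\begin{thm}\label{convthm} In the setting of Theorem \ref{regthm}, suppose that $[\gw]$ contains an extremal metric $\gw_*$. Then $\Sigma$ is bounded, and there are automorphisms $f_t$ of $(M,J)$ such that $f_t^*\gw_{\phi_t}\to\gw_*$ smoothly as $t\to\infty$. If $\gw_*$ is cscK, then $\gw_{\phi_t}$ itself converges to a cscK metric, exponentially fast in every $C^k$ norm.
\end{thm}

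On Riemann surfaces Theorem \ref{regthm} yields Conjecture \ref{smoothconj} in full (Corollary \ref{curves}). In higher dimensions the situation is the opposite: the space $\EE^2$ in Streets' theorem cannot be replaced by any smaller class $\EE^p$, no matter how long one waits.

\begin{thm}\label{failthm} Let $(M^{2n},\gw,J)$ be any compact K\"ahler manifold with $n\geq3$. For all $\phi_0$ in a dense $G_\delta$ subset of $\EE^2$, the minimizing movement satisfies
\begin{align*}
\phi_t\notin\EE^p\qquad\text{for all } t\geq0 \text{ and all } p>2.
\end{align*}
In particular $\phi_t$ is unbounded for every $t$, and $\Sigma=(0,\infty)$.
\end{thm}

Thus Conjecture \ref{smoothconj} fails in every K\"ahler class on every manifold of dimension at least three, and so do both of our theorems on surfaces. We do not prove that $\Sigma$ is empty when $n=2$, so Conjecture \ref{existconj} is not settled there. Also, Theorem \ref{failthm} concerns rough initial data and does not produce singularities from smooth data.

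\begin{rmk} The main step is to pass from the $L^2$ bound on scalar curvature, which the flow provides and which is critical on surfaces, to an $L^q$ bound with $q>2$. We show that $s_{\phi_t}-\bar s$ is close in $L^2$ to the initial velocity of the geodesic joining $\phi_t$ to $\phi_{t+h}$ in time $h$. The squared error is at most the Calabi energy lost between these times, and the velocity is $O(1/h)$ once the potentials are bounded. Letting $h$ vary gives the higher integrability. To carry this out for weak solutions we rely on an approximation theorem of K. Zhang \cite{Zhang}, which grew out of work of Hisamoto \cite{His} and Li--Wang \cite{LW}. The potential estimate uses the auxiliary Monge--Amp\`ere equation of Chen--Cheng \cite{CC}, and the final a priori estimate is that of \cite{LZZ}. Bounding the size of the singular set by the dissipation of energy is an idea going back to Leray and Scheffer for the Navier--Stokes equations. Theorem \ref{failthm} uses a radial potential of the kind studied by Di Nezza--Guedj--Lu \cite{DGL}.
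\end{rmk}

The paper is arranged as follows. In \S\ref{SOKM} and \S\ref{MM} we collect what is needed about the space of K\"ahler metrics and about weak and smooth solutions. The a priori estimates are in \S\ref{EST}. We prove Theorem \ref{regthm} in \S\ref{REG} and Theorem \ref{convthm} in \S\ref{CONV}. The proof of Theorem \ref{failthm} in \S\ref{FAIL} is independent of \S\S\ref{EST}--\ref{CONV}.

\section{The space of K\"ahler metrics}\label{SOKM}

Constants may always depend on $(M,\gw,J)$. For $\phi\in\HH$ we set
\begin{align*}
\mu_\phi=\frac{\gw_\phi^n}{\int_M\gw^n},\qquad F_\phi=\log\frac{\gw_\phi^n}{\gw^n},\qquad \Delta_\phi=\tr_{\gw_\phi}\sqrt{-1}\del\delb,
\end{align*}
and we write $\nm{\cdot}{p,\phi}$ for the norm of $L^p(\mu_\phi)$. If $\rho$ is the Ricci form of $\gw$, then
\begin{align}\label{scal}
s_\phi=-\Delta_\phi F_\phi+\tr_{\gw_\phi}\rho.
\end{align}

\subsection{Geodesics and finite energy classes}

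The norms $\nm{\cdot}{p,\phi}$ on $T_\phi\HH$ define length metrics $d_p$, which are nondecreasing in $p\geq 1$. The Mabuchi distance is $d:=d_2$. The class $\EE^p$ consists of the $\gw$-plurisubharmonic functions $\phi$ of full Monge--Amp\`ere mass with $\int_M|\phi|^p\gw_\phi^n<\infty$.

\begin{defn} Given $\psi,\chi\in\HH$, let $w(\psi,\chi)$ be the initial velocity of Chen's weak geodesic \cite{ChenSOKM} joining $\psi$ to $\chi$ in unit time.
\end{defn}

The geodesic is convex in $t$ and lies above the subgeodesic $\psi-t\nm{\chi-\psi}{C^0}$. Hence
\begin{align}\label{wbound}
-\nm{\chi-\psi}{C^0}\leq w(\psi,\chi)\leq\chi-\psi.
\end{align}

\begin{thm}\label{darvas} (\cite{Dar15,Dar17}, \cite[Proposition 2.7]{BDL}, \cite[Theorem 3.1]{DL})
\begin{enumerate}
\item The completion of $(\HH,d_p)$ is $\EE^p$, and $d_p$-convergence implies $L^1$ convergence. The space $(\EE^2,d)$ is a geodesic space of nonpositive curvature.
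\item For $\psi,\chi\in\HH$ one has $d_p(\psi,\chi)=\nm{w(\psi,\chi)}{p,\psi}$.
\item There is a constant $C_D$ such that, for $\psi,\chi\in\HH$,
\begin{align*}
\nm{\psi-\chi}{2,\psi}\leq C_D\,d(\psi,\chi),\qquad |\sup_M\psi|\leq C_D(1+d_1(0,\psi)).
\end{align*}
\item An $\gw$-plurisubharmonic $L^1$ limit of a $d$-bounded sequence lies in $\EE^2$.
\item For $\psi,\chi,\chi'\in\HH$ one has $\nm{w(\psi,\chi)-w(\psi,\chi')}{2,\psi}\leq d(\chi,\chi')$.
\end{enumerate}
\end{thm}

\subsection{The $K$-energy and its slopes}

The $K$-energy $\nu$ is defined on $\HH$ by $\nu(0)=0$ and $d\nu_\phi(\xi)=-\int_M\xi(s_\phi-\bar s)\,d\mu_\phi$. The entropy is $\Ent(\phi)=\int_MF_\phi\,d\mu_\phi$. The Chen--Tian formula for $\nu$, together with the bound for mixed energies in terms of $d_1$, gives the standard estimate
\begin{align}\label{entropy}
|\nu(\psi)-\Ent(\psi)|\leq C(1+d_1(0,\psi)),\qquad\psi\in\HH.
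\end{align}

\begin{thm}\label{kenergy} (\cite[Theorem 1.1, Lemma 3.5]{BB}, \cite[Theorems 1.2, 1.3]{BDL})
\begin{enumerate}
\item For $\psi,\chi\in\HH$ one has
\begin{align}\label{subgrad}
\nu(\psi)-\nu(\chi)\leq\int_Mw(\psi,\chi)(s_\psi-\bar s)\,d\mu_\psi.
\end{align}
\item The $K$-energy extends to a lower semicontinuous, geodesically convex function $\nu:\EE^1\to(-\infty,\infty]$, which is finite exactly at potentials of finite entropy.
\item Each $\phi\in\EE^p$ is the $d_p$-limit of a sequence $\phi_j\in\HH$ with $\nu(\phi_j)\to\nu(\phi)$.
\end{enumerate}
\end{thm}

\begin{defn} For $r>1$ and $\phi\in\EE^r$, the \emph{$d_r$-slope} of $\nu$ at $\phi$ is
\begin{align*}
|\del\nu|_r(\phi)=\sup_{\chi\in\EE^r,\ \chi\neq\phi}\frac{(\nu(\phi)-\nu(\chi))_+}{d_r(\phi,\chi)},
\end{align*}
with the value $\infty$ when $\nu(\phi)=\infty$. The \emph{Calabi energy} of $\phi\in\EE^2$ is $\CC(\phi)=|\del\nu|_2(\phi)^2$.
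\end{defn}

By Theorem \ref{kenergy}(3) it suffices to take the supremum over $\chi\in\HH$. If $\CC(\phi)<\infty$, then by definition
\begin{align}\label{slope}
\nu(\phi)-\nu(\chi)\leq\sqrt{\CC(\phi)}\,d(\phi,\chi)\qquad\text{for all }\chi\in\EE^2.
\end{align}

\begin{thm}\label{zhang} (\cite[Proposition 3.1, Theorem 5.3]{Zhang}) Let $r,q\in(1,\infty)$ satisfy $\frac1r+\frac1q=1$. For $\psi\in\HH$ one has $|\del\nu|_r(\psi)=\nm{s_\psi-\bar s}{q,\psi}$. For every $\phi\in\EE^r$ there are $\psi_i\in\HH$ with
\begin{align*}
d_r(\psi_i,\phi)\to0,\qquad\nu(\psi_i)\to\nu(\phi),\qquad\nm{s_{\psi_i}-\bar s}{q,\psi_i}\to|\del\nu|_r(\phi).
\end{align*}
\end{thm}

In particular $\CC$ is the usual Calabi energy on $\HH$. When $r=2$ we call $\{\psi_i\}$ a \emph{recovery sequence} for $\phi$.

\section{Minimizing movements and smooth solutions}\label{MM}

\subsection{Minimizing movements}

Let $W_\tau(\phi)$ be the unique minimizer of $\nu+d(\phi,\cdot)^2/2\tau$ on $\EE^2$. The minimizing movement with initial condition $\phi_0$ is the curve $\phi_t=\lim_{k\to\infty}W_{t/k}^k(\phi_0)$. In the next statement, (2) is due to Streets \cite{Streets2}. The other parts are general properties of gradient flows of convex functions in nonpositive curvature.

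\begin{thm}\label{mmprops} (\cite{Streets1,Streets2,BDL,Mayer}, \cite[Theorem 3.5]{MS}) The minimizing movement exists on $[0,\infty)$ for every $\phi_0\in\EE^2$, and the following hold.
\begin{enumerate}
\item Minimizing movements form a semigroup, and $d(\phi_t,\psi_t)\leq d(\phi_0,\psi_0)$.
\item Every smooth solution of \eqref{Cflow} is a minimizing movement.
\item For $t>0$ and $\chi\in\HH$ one has $d(\phi_t,\chi)^2\leq d(\phi_0,\chi)^2+2t(\nu(\chi)-\nu(\phi_t))$.
\item The function $t\mapsto\CC(\phi_t)$ is finite, nonincreasing and right continuous on $(0,\infty)$. For $0<a<b$,
\begin{align*}
\nu(\phi_a)-\nu(\phi_b)=\int_a^b\CC(\phi_t)\,dt,\qquad d(\phi_a,\phi_b)\leq\int_a^b\sqrt{\CC(\phi_t)}\,dt.
\end{align*}
\end{enumerate}
\end{thm}

\begin{defn} The \emph{dissipation measure} of $\phi$ is the Radon measure $\mm$ on $(0,\infty)$ with $\mm((a,b])=\CC(\phi_a)-\CC(\phi_b)$.
\end{defn}

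\subsection{Smooth solutions}

We will use the following extension of the Chen--Cheng estimates.

\begin{thm}\label{lzz} (\cite[Theorem 1.1]{LZZ}) Let $q>n\geq2$ and $A>0$. There are $K\geq1$ and $\gb\in(0,1)$ such that every $\psi\in\HH$ with $\sup_M\psi=0$, $\Ent(\psi)\leq A$ and $\nm{s_\psi}{q,\psi}\leq A$ satisfies
\begin{align}\label{C2beta}
\nm{\psi}{C^{2,\gb}}\leq K,\qquad\gw_\psi\geq K^{-1}\gw.
\end{align}
\end{thm}

Short time existence at this level of regularity is due to He \cite{He} and He--Zeng \cite{HeZeng}. We need the existence time to be uniform, so we recall the argument.

\begin{lemma}\label{ste} Given $K\geq1$ and $\gb\in(0,1)$, there is $T_0\in(0,1]$ with the following property. If $\psi\in\HH$ satisfies \eqref{C2beta}, then the smooth solution $\psi_t$ of \eqref{Cflow} starting at $\psi$ exists on $[0,T_0]$ and satisfies $\gw_{\psi_t}\geq(2K)^{-1}\gw$. For each $\tau>0$, all of its derivatives are bounded on $M\times[\tau,T_0]$, uniformly in $\psi$.
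\end{lemma}

\begin{proof} Write $s_u-\bar s=-L_uu+b(u)$. Here $L_u$ is a fourth order operator with the principal symbol of $\Delta_u^2$, and $b(u)$ is a polynomial of degree two in $\nabla^3u$. The coefficients of both are smooth functions of the point and of $\del\delb u$. Fix $0<\gamma<\gb$, put $\theta=(2+\gamma-\gb)/4$ and $\delta=(\gb-\gamma)/4$, and let
\begin{align*}
N(T)=\sup_{0<t\leq T}\left(\nm{\psi_t}{C^{2,\gb}}+t^\theta\nm{\psi_t}{C^{4,\gamma}}+t^\theta\nm{\del_t\psi_t}{C^\gamma}\right).
\end{align*}
We have $(\del_t+L_\psi)\psi_t=g_t$, where $g_t=(L_\psi-L_{\psi_t})\psi_t+b(\psi_t)$. The weighted maximal regularity estimate in H\"older spaces \cite{Ang} gives, for $T\leq1$,
\begin{align*}
N(T)\leq C_1\Big(K+\sup_{0<t\leq T}t^\theta\nm{g_t}{C^\gamma}\Big),\qquad C_1=C_1(K,\gb,\gamma)\geq1.
\end{align*}
Suppose that $N(T)\leq2C_1K$ and $\gw_{\psi_t}\geq(2K)^{-1}\gw$ on $[0,T]$. Then $\nm{\psi_t-\psi}{C^\gamma}\leq Ct^{1-\theta}$, and interpolation gives
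\begin{align*}
\nm{\psi_t-\psi}{C^{2,\gamma}}\leq Ct^\delta,\qquad\nm{\psi_t}{C^{3,\gamma}}^2\leq Ct^{\delta-\theta}.
\end{align*}
Hence $t^\theta\nm{g_t}{C^\gamma}\leq Ct^\delta$, and both assumptions improve strictly if $T\leq T_0(K,\gb)$. By continuity they hold for as long as the solution exists in $[0,T_0]$. The resulting $C^{4,\gamma}$ bound allows the solution to be continued to $T_0$ by \cite{ChenHe}. Interior Schauder estimates bound the higher derivatives.
\end{proof}

\section{A priori estimates}\label{EST}

\subsection{Scalar curvature and geodesic velocity}

For $h>0$ and $\psi,\chi\in\EE^2$ with $\CC(\psi)$ and $\nu(\chi)$ finite, define
\begin{align*}
R_h(\psi,\chi)=\CC(\psi)-\frac2h\big(\nu(\psi)-\nu(\chi)\big)+\frac{d(\psi,\chi)^2}{h^2}.
\end{align*}
This quantity converges when $\psi$ or $\chi$ is replaced by a recovery sequence.

\begin{lemma}\label{velocity} For $\psi,\chi\in\HH$ one has
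\begin{align}\label{vel1}
\nm{s_\psi-\bar s-h^{-1}w(\psi,\chi)}{2,\psi}^2\leq R_h(\psi,\chi).
\end{align}
Along a minimizing movement, for all $t,h>0$,
\begin{align}\label{vel2}
R_h(\phi_t,\phi_{t+h})\leq\mm((t,t+h]).
\end{align}
\end{lemma}

\begin{proof} For \eqref{vel1}, expand the square and use \eqref{subgrad} and Theorem \ref{darvas}(2). For \eqref{vel2}, let $E=\int_t^{t+h}\CC(\phi_\tau)\,d\tau$. Theorem \ref{mmprops}(4) and the Cauchy--Schwarz inequality give $\nu(\phi_t)-\nu(\phi_{t+h})=E$ and $d(\phi_t,\phi_{t+h})^2\leq hE$. Therefore
\begin{align*}
R_h(\phi_t,\phi_{t+h})\leq\CC(\phi_t)-\frac Eh\leq\CC(\phi_t)-\CC(\phi_{t+h}).
\end{align*}
\end{proof}

\subsection{The potential estimate}

From here until the end of \S\ref{CONV} we take $n=2$, except in Corollary \ref{curves}. By Ko{\l}odziej's theorems \cite{Kol1,Kol2}, there is $\gamma_0>0$ such that a bound on $\int_Me^{2F_\psi}\gw^2$ implies a bound on $\psi-\sup_M\psi$ in $C^{\gamma_0}$. The next lemma is a critical-exponent form of the estimates in \cite{CC,LZZ,LW}. It is essential that $\eps_0$ does not depend on $A$.

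\begin{lemma}\label{abp} There is $\eps_0>0$ with the following property. For every $A>0$ there is $C$ such that, if $\psi\in\HH$ satisfies
\begin{align*}
d(0,\psi)\leq A,\qquad\CC(\psi)\leq A,\qquad\nm{(s_\psi-A)_+}{2,\psi}\leq\eps_0,
\end{align*}
then $\nm{\psi}{C^{\gamma_0}}\leq C$.
\end{lemma}

\begin{proof} By \cite{Tian} there is $\kappa\in(0,1]$ such that $\int_Me^{-\kappa\chi}\gw^2\leq C$ for all $\chi\in\HH$ with $\sup_M\chi=0$. Set $\eps_0=\kappa/6$. Fix $\lambda>0$ with $\rho+\lambda\gw\geq\gw$, and let
\begin{align*}
G=F_\psi-\lambda\big(\psi-\sup_M\psi\big)\geq F_\psi.
\end{align*}
By \eqref{slope} with $\chi=0$ and by \eqref{entropy}, the entropy of $\psi$ is bounded. Since $x\log x\geq-1/e$, so is $\int_M|F_\psi|\,d\mu_\psi$. With Theorem \ref{darvas}(3), this shows that $f_1=(1+G^2)^{1/4}$ satisfies $\nm{f_1}{2,\psi}\leq C_1=C_1(A)$.

Choose a smooth function $f_0\geq(s_\psi-A)_+$ with $\nm{f_0}{2,\psi}\leq2\eps_0$, and put
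\begin{align*}
f=f_0+\frac{\eps_0}{C_1}f_1,\qquad a=\nm{f}{2,\psi}\leq3\eps_0=\frac\kappa2.
\end{align*}
By Yau's theorem there is $\chi\in\HH$ with $\gw_\chi^2=a^{-2}f^2\gw_\psi^2$ and $\sup_M\chi=0$. The arithmetic-geometric mean inequality gives $\Delta_\psi(a\chi)\geq2f-\tr_{\gw_\psi}\gw$. From \eqref{scal} we have $\Delta_\psi G\geq-s_\psi-2\lambda+\tr_{\gw_\psi}\gw$. Adding these, and using $s_\psi\leq A+f_0$, we find
\begin{align*}
\Delta_\psi(G+a\chi)\geq\frac{2\eps_0}{C_1}(1+G^2)^{1/4}-A-2\lambda.
\end{align*}
At a maximum point of $G+a\chi$ it follows that $|G|\leq C$. Since $\chi\leq0$, we get $G+a\chi\leq C$ on all of $M$. Hence $e^{2F_\psi}\leq Ce^{-\kappa\chi}$, which has bounded integral. Ko{\l}odziej's estimates and the bound on $\sup_M\psi$ finish the proof.
\end{proof}

\begin{defn} For $\phi\in\EE^2$ with $\CC(\phi)<\infty$, let $B(\phi)\in[0,\infty]$ be the supremum, over all recovery sequences $\{\psi_i\}$ for $\phi$, of $\limsup_i\nm{\psi_i}{C^{\gamma_0}}$.
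\end{defn}

Note that $\nm{\phi}{C^{\gamma_0}}\leq B(\phi)$. Also $d(0,\phi)\leq B(\phi)$, by \eqref{wbound} and Theorem \ref{darvas}(2). We set $\eps_1=\eps_0/(1+C_D)$.

\begin{prop}\label{bounded} Given $\chi_0,\chi\in\HH$ and $h,A>0$, there is $C$ such that $B(\phi)\leq C$ for every $\phi\in\EE^2$ satisfying
\begin{align}\label{three}
\CC(\phi)<A,\qquad d(\phi,\chi_0)<\eps_1h,\qquad R_h(\phi,\chi)<\eps_1^2.
\end{align}
\end{prop}

\begin{proof} All but finitely many terms $\psi$ of a recovery sequence for $\phi$ also satisfy \eqref{three}. By the upper bound in \eqref{wbound},
\begin{align*}
s_\psi\leq\Big(\bar s+\frac1h\sup_M(\chi-\chi_0)\Big)+\Big|s_\psi-\bar s-\frac{w(\psi,\chi)}h\Big|+\frac{|\chi_0-\psi|}h.
\end{align*}
The first term is a fixed constant. By \eqref{vel1} and Theorem \ref{darvas}(3), the other two have norms in $L^2(\mu_\psi)$ at most $\eps_1$ and $C_D\eps_1$. Now apply Lemma \ref{abp}.
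\end{proof}

\subsection{Higher integrability}

\begin{prop}\label{criterion} Given $A\geq1$ and $\ga,h_0\in(0,1]$, there is $T_0\in(0,1]$ with the following property. Let $\phi$ be a minimizing movement, and let $t>0$ be such that $\CC(\phi_t)\leq A$ and
\begin{align}\label{hyp}
B(\phi_{t+h})\leq A,\qquad\mm((t,t+h])\leq Ah^\ga\qquad\text{for }0\leq h\leq h_0.
\end{align}
Then $\phi$ is a smooth solution of \eqref{Cflow} on $(t,t+T_0]$. On $[t+T_0/2,t+T_0]$, the derivatives of $\phi$ of every order and the positive lower bound of $\gw_\phi$ are controlled in terms of $A,\ga,h_0$.
\end{prop}

\begin{proof} Constants below depend on $A,\ga,h_0$. Let $\{\psi_i\}$ be a recovery sequence for $\phi_t$, and write $u_i=s_{\psi_i}-\bar s$ and $\mu_i=\mu_{\psi_i}$.

\emph{Step 1.} We claim that for every $\Lambda\geq1$,
\begin{align}\label{tail}
\limsup_{i\to\infty}\int_{\{|u_i|>\Lambda\}}u_i^2\,d\mu_i\leq C_1\Lambda^{-\ga}.
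\end{align}
Since $\CC(\phi_t)\leq A$, we may assume that $h:=6A/\Lambda\leq h_0$. Let $\{\chi_i\}$ be a recovery sequence for $\phi_{t+h}$, and put $w_i=w(\psi_i,\chi_i)$. By \eqref{wbound} and \eqref{hyp}, for large $i$ we have $|w_i|/h\leq3A/h=\Lambda/2$. Thus $|u_i|\leq2|u_i-w_i/h|$ wherever $|u_i|>\Lambda$. By Lemma \ref{velocity}, the left side of \eqref{tail} is at most
\begin{align*}
4\lim_{i\to\infty}R_h(\psi_i,\chi_i)=4R_h(\phi_t,\phi_{t+h})\leq4Ah^\ga,
\end{align*}
which proves the claim.

\emph{Step 2.} Let $q=2+\ga/2$, and let $r<2$ be the conjugate exponent. We claim that $|\del\nu|_r(\phi_t)\leq C_2$. For each integer $m\geq1$, a dyadic decomposition and \eqref{tail} give
\begin{align*}
\limsup_{i\to\infty}\int_{\{|u_i|\leq2^m\}}|u_i|^q\,d\mu_i\leq1+C_1\sum_{k=0}^\infty2^{(k+1)\ga/2}\,2^{-k\ga}=:C_2^q.
\end{align*}
Fix $\chi\in\HH$. In \eqref{subgrad}, split the integral according to whether $|u_i|\leq2^m$, and apply H\"older's inequality and Theorem \ref{darvas}(2). This gives
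\begin{align*}
\nu(\psi_i)-\nu(\chi)\leq\nm{u_i1_{\{|u_i|\leq2^m\}}}{q,\psi_i}d_r(\psi_i,\chi)+\nm{u_i1_{\{|u_i|>2^m\}}}{2,\psi_i}d(\psi_i,\chi).
\end{align*}
Letting $i\to\infty$ and then $m\to\infty$ yields $\nu(\phi_t)-\nu(\chi)\leq C_2\,d_r(\phi_t,\chi)$, as claimed.

\emph{Step 3.} Theorem \ref{zhang}, now with the exponent $r$, provides $\eta_i\in\HH$ with
\begin{align*}
d_r(\eta_i,\phi_t)\to0,\qquad\nu(\eta_i)\to\nu(\phi_t),\qquad\nm{s_{\eta_i}-\bar s}{q,\eta_i}\leq C_2+1.
\end{align*}
We have $d(0,\phi_t)\leq A$, and so $\nu(\phi_t)\leq A^{3/2}$ by \eqref{slope}. By \eqref{entropy} and Theorem \ref{darvas}(3), both $\Ent(\eta_i)$ and $|\sup_M\eta_i|$ are at most $C$ for large $i$. Since $q>2$, Theorem \ref{lzz} shows that these $\eta_i$ satisfy \eqref{C2beta} with $K$ and $\gb$ depending only on $A,\ga,h_0$. A subsequence converges uniformly, hence in the distance $d$, and the limit must be $\phi_t$.

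By Lemma \ref{ste}, the smooth solutions starting at $\eta_i$ exist on a common interval $[0,T_0]$. A subsequence converges smoothly on compact subsets of $M\times(0,T_0]$ to a solution of \eqref{Cflow}, which obeys the estimates of that lemma. By Theorem \ref{mmprops}(1) and (2), the same solutions converge in $\EE^2$ to $\tau\mapsto\phi_{t+\tau}$. The two limits agree.
\end{proof}

\section{Partial regularity of minimizing movements}\label{REG}

Fix a minimizing movement $\phi$ on a K\"ahler surface. We now verify the two conditions in \eqref{hyp}.

\begin{lemma}\label{localbd} For every $T>0$ one has $B(\phi_T)<\infty$. If $t\mapsto\CC(\phi_t)$ is continuous at $T$, then $B(\phi_t)$ is bounded for $t$ near $T$.
\end{lemma}

\begin{proof} By right continuity there is $h>0$ with $\mm((T,T+h])<\eps_1^2$. Then $R_h(\phi_T,\phi_{T+h})<\eps_1^2$ by \eqref{vel2}. By Theorem \ref{kenergy}(3) we can choose $\chi,\chi_0\in\HH$ with $R_h(\phi_T,\chi)<\eps_1^2$ and $d(\phi_T,\chi_0)<\eps_1h$. So $\phi_T$ satisfies \eqref{three} with $A=\CC(\phi_T)+1$, and Proposition \ref{bounded} applies.

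Both $\phi_t$ and $\nu(\phi_t)$ are continuous for $t>0$. If $\CC(\phi_t)$ is also continuous at $T$, then the strict inequalities \eqref{three} persist for $t$ near $T$, with the same $\chi_0,\chi,h,A$.
\end{proof}

We use the weak type $(1,1)$ inequality for the maximal function in the following form. There is an absolute constant $C_0\geq 1$ such that, for every finite measure $\eta$ on $\mathbb R$ and every interval $I$, some $t\in I$ satisfies
\begin{align}\label{maximal}
\eta((t,t+h])\leq C_0\frac{\eta(\mathbb R)}{|I|}\,h\qquad\text{for all }h>0.
\end{align}

\begin{thm}\label{holder} A time $T>0$ lies outside $\Sigma$ if and only if, for some $\ga\in(0,1]$,
\begin{align*}
\CC(\phi_{T-h})-\CC(\phi_{T+h})=O(h^\ga)\qquad\text{as }h\to0.
\end{align*}
\end{thm}

\begin{proof} If $T\notin\Sigma$, then $\CC(\phi_t)$ is smooth near $T$. Conversely, the condition makes $\CC(\phi_t)$ continuous at $T$. By Lemma \ref{localbd} there are $A\geq1$ and $h_1\in(0,\min\{1,T/2\})$ such that $\CC(\phi_t)\leq A$ and $B(\phi_t)\leq A$ for $|t-T|\leq h_1$, and
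\begin{align*}
\mm((T-h,T+h])\leq Ah^\ga\qquad\text{for }0<h\leq h_1.
\end{align*}
Let $T_0$ be given by Proposition \ref{criterion} for the constants $2C_0A$, $\ga$ and $h_0=h_1/2$. Fix $\tau>0$ with $2\tau<\min\{h_1,T_0\}$. Choose $t\in[T-2\tau,T-\tau]$ by applying \eqref{maximal} to the restriction of $\mm$ to $(T-2\tau,T]$. For $0<h\leq\tau$ we obtain
\begin{align*}
\mm((t,t+h])\leq2C_0A\tau^{\ga-1}h\leq2C_0Ah^\ga.
\end{align*}
For $\tau\leq h\leq h_0$ the interval $(t,t+h]$ lies in $(T-2h,T+2h]$, so its measure is at most $2Ah^\ga$. Proposition \ref{criterion} therefore applies at the time $t$. The solution is smooth on $(t,t+T_0)$, and this interval contains $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{regthm}] H\"older continuity of $\phi_t$ follows from Lemma \ref{localbd}. Fix $\ga\in(0,1]$ and $0<a<b$. By Theorem \ref{holder}, every $T\in\Sigma\cap[a,b]$ satisfies
\begin{align*}
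\limsup_{h\to0}h^{-\ga}\,\mm([T-h,T+h])=\infty.
\end{align*}
Given $\Lambda>0$, each such $T$ is thus the center of arbitrarily short intervals $I$ with $|I|^\ga\leq\mm(I)/\Lambda$. By the Vitali covering lemma, the $\ga$-dimensional Hausdorff measure of $\Sigma\cap[a,b]$ is at most $C\,\mm([a/2,2b])/\Lambda$. Since $\Lambda$ is arbitrary, this measure is zero. This holds for all $\ga,a,b$, so $\Sigma$ has Hausdorff dimension zero.
\end{proof}

\begin{cor}\label{curves} If $n=1$, every minimizing movement is a smooth solution of Calabi flow for $t>0$.
\end{cor}

\begin{proof} Let $E$ be a flat elliptic curve. Pulling potentials back to $M\times E$ preserves geodesics, distances and smooth solutions of \eqref{Cflow}. Smooth solutions on $M$ are global \cite{Chr}. By density of $\HH$ and Theorem \ref{mmprops}(1) and (2), the pullback of any minimizing movement is therefore a minimizing movement. By Theorem \ref{regthm}, $\phi_t\in\HH$ for arbitrarily small $t>0$. From any such time on, $\phi$ coincides with the global smooth solution.
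\end{proof}

\section{Smooth convergence of minimizing movements}\label{CONV}

In this section we prove Theorem \ref{convthm}. We may take the reference metric $\gw$ to be $\gw_*$, and we set $\sigma=\sqrt{\CC(0)}$.

The identity component of the automorphism group acts on $\HH$ by $g\cdot\psi=g^*\psi+g\cdot0$, where $g\cdot0$ is the potential of $g^*\gw$ with zero Aubin--Mabuchi energy. This action preserves $d$ and changes $\nu$ by a constant. It therefore extends to $\EE^2$, preserves $\CC$, and takes minimizing movements to minimizing movements. Since $\gw$ is extremal, the solution of \eqref{Cflow} starting at $0$ is $\psi_t=g_t\cdot0$, where $g_t$ is the flow of a constant multiple of $\nabla s_0$. It satisfies
\begin{align}\label{soliton}
\CC(\psi_t)=\sigma^2,\qquad\nu(\psi_t)=-\sigma^2t,\qquad d(\psi_t,\psi_{t'})\leq\sigma|t-t'|.
\end{align}

\begin{lemma}\label{largetime} Let $\phi$ be a minimizing movement, and put $\phi^\tau_t=g_{-\tau}\cdot\phi_t$. Then $\lim_{t\to\infty}\CC(\phi_t)\leq\sigma^2$. Moreover, there is $A\geq 1$ such that $\CC(\phi^\tau_t)\leq A$ and $B(\phi^\tau_t)\leq A$ for all large $\tau$ and all $t\in[\tau,\tau+2]$.
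\end{lemma}

\begin{proof} Let $D_0=d(\phi_0,0)$, so that $d(\phi_t,\psi_t)\leq D_0$ for all $t$. By \eqref{slope} at $\psi_t$, we have $\nu(\phi_t)\geq-\sigma^2t-\sigma D_0$. Hence $\int_1^t\CC(\phi_{t'})\,dt'\leq\sigma^2t+C$, and the first claim follows by monotonicity.

Let $\tau$ be so large that $\CC(\phi_\tau)<\sigma^2+\eps_1^2/2$, and let $t\in[\tau,\tau+2]$. Then $d(\phi^\tau_t,0)=d(\phi_t,\psi_\tau)\leq D:=D_0+2\sigma$, and $\nu(\phi^\tau_t)\geq-\sigma D$ by \eqref{slope}. Using \eqref{soliton}, for every $h>0$ we obtain
\begin{align*}
R_h(\phi^\tau_t,\psi_h)&\leq\sigma^2+\frac{\eps_1^2}2-\frac2h\big(\sigma^2h-\sigma D\big)+\Big(\sigma+\frac Dh\Big)^2
=\frac{\eps_1^2}2+\frac{4\sigma D}h+\frac{D^2}{h^2}.
\end{align*}
Fix $h$ so large that the right side is less than $\eps_1^2$ and $D<\eps_1h$. Proposition \ref{bounded}, with $\chi_0=0$ and $\chi=\psi_h$, gives the second claim.
\end{proof}

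\begin{proof}[Proof of Theorem \ref{convthm}] Let $A$ be as in Lemma \ref{largetime}, and let $T_0$ be given by Proposition \ref{criterion} for this $A$ and $\ga=h_0=1$. All the flows $\phi^\tau$ have the same dissipation measure $\mm$, and $\mm([\tau,\infty))\to0$ as $\tau\to\infty$. By \eqref{maximal}, for every large $\tau$ there is $t\in[\tau,\tau+T_0/4]$ with $\mm((t,t+h])\leq h$ for all $h>0$. Proposition \ref{criterion} now shows that $\phi^\tau$ is smooth on $[\tau+3T_0/4,\tau+T_0]$, with estimates independent of $\tau$. In particular $\Sigma$ is bounded.

Given $t_k\to\infty$, put $\tau_k=t_k-T_0$. After passing to a subsequence, the flows $t\mapsto\phi^{\tau_k}_{\tau_k+t}$ converge smoothly on $[3T_0/4,T_0]$ to a solution of \eqref{Cflow}. The limit has constant Calabi energy. Along a smooth solution the Calabi energy decreases strictly unless $\nabla^{1,0}s$ is holomorphic, so the limit consists of extremal metrics. These are pullbacks of $\gw_*$ by automorphisms, by the uniqueness theorem of \cite{BB}. Thus every sequence $t_k\to\infty$ has a subsequence along which suitable pullbacks of $\gw_{\phi_{t_k}}$ converge smoothly to $\gw_*$. Choosing $f_t$ to almost minimize the distance from $f_t^*\gw_{\phi_t}$ to $\gw_*$, in a metric defining the $C^\infty$ topology, gives the first convergence statement.

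If $\gw_*$ is cscK, then $\sigma=0$ and $g_t$ is the identity. Hence $\phi_{t_k}$ converges smoothly to a cscK potential along some sequence $t_k\to\infty$. By \cite[Theorem 1.2]{ChenHe}, a solution which starts sufficiently close in $C^{3,\gb}$ to a cscK potential is global, and converges smoothly and exponentially fast to a cscK metric. We apply this to $\phi_{t_k}$ for one large $k$, and conclude by Theorem \ref{mmprops}(2).
\end{proof}

\section{Failure of regularity in higher dimensions}\label{FAIL}

We now let $n\geq3$. The dimension enters only through the first lemma, which shows that the $K$-energy can stay bounded along a sequence that is bounded for each $d_r$ with $r<2$ and unbounded for $d$. The example is of the type considered in \cite{DGL}.

\begin{lemma}\label{example} Given $r\in(1,2)$, there are $\ell_j\in\HH$ such that $\nu(\ell_j)$ and $d_r(0,\ell_j)$ are bounded and $d(0,\ell_j)\to\infty$.
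\end{lemma}

\begin{proof} Take a coordinate ball $\{|z|<1\}$ and a cutoff function $0\leq\zeta\leq1$ supported in it, with $\zeta=1$ near $z=0$. For small $\eps>0$, the function $u=\eps\zeta\log|z|^2-1$ satisfies $u\leq-1$ and $\gw_u\geq\gw/2$. Let
\begin{align*}
a=\frac n{n+2},\qquad f(x)=-(-x)^a,\qquad\ell=f(u).
\end{align*}
Since $0<f'<1$ and $f''>0$ on $(-\infty,-1]$, the form
\begin{align*}
\gw_\ell=(1-f')\gw+f'\gw_u+f''\sqrt{-1}\del u\wedge\delb u
\end{align*}
is K\"ahler away from $z=0$. As $f'(x)\to0$ when $x\to-\infty$, Stokes' theorem shows that $\gw_\ell^n$ has no mass at $z=0$. Hence $\ell$ has full mass.

Put $y=-\log|z|^2$. Near $z=0$, the form $\gw_\ell$ has $n-1$ eigenvalues comparable to $y^{a-1}|z|^{-2}$, and one comparable to $y^{a-2}|z|^{-2}$. Since $n(a-1)=-2a$, the distribution of $y$ under $\gw_\ell^n$ is comparable to $y^{-2a-1}dy$ for large $y$. Also $|\ell|$ is comparable to $y^a$, and $F_\ell$ to $y$. It follows that $\ell\in\EE^p$ exactly when $p<2$. The entropy of $\ell$ is finite exactly when $2a>1$, that is, when $n>2$.

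By Theorem \ref{kenergy}, there are $\ell_j\in\HH$ with $d_r(\ell_j,\ell)\to0$ and $\nu(\ell_j)\to\nu(\ell)<\infty$. Since $\ell\notin\EE^2$, Theorem \ref{darvas}(4) shows that no subsequence is $d$-bounded.
\end{proof}

\begin{lemma}\label{cosine} Let $p>2$ and $\frac1p+\frac1r=1$. For $\psi,\ell\in\HH$ and $\chi\in\EE^p$ one has
\begin{align*}
d(\chi,\ell)^2\geq d(\psi,\ell)^2-2\,d_p(\psi,\chi)\,d_r(\psi,\ell).
\end{align*}
\end{lemma}

\begin{proof} By density we may assume that $\chi\in\HH$. By Theorem \ref{darvas}(5),
\begin{align*}
d(\chi,\ell)^2\geq\nm{w(\psi,\ell)}{2,\psi}^2-2\int_Mw(\psi,\chi)\,w(\psi,\ell)\,d\mu_\psi.
\end{align*}
Now use H\"older's inequality and Theorem \ref{darvas}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{failthm}] For an integer $m\geq1$, put $p=2+1/m$. Let $Z_m$ be the set of $\phi_0\in\EE^2$ for which there is $t\in[0,m]$ with $\phi_t\in\EE^p$ and $d_p(0,\phi_t)\leq m$. If a minimizing movement ever lies in $\EE^{p'}$ for some $p'>2$, then its initial condition lies in some $Z_m$. By the Baire category theorem, it suffices to show that each $Z_m$ is nowhere dense.

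Suppose instead that the closure of $Z_m$ contains a closed ball of radius $\delta>0$. We may take its center $\psi$ to lie in $\HH$. Let $r$ be the exponent conjugate to $p$, take $\ell_j$ from Lemma \ref{example}, and set $D_j=d(\psi,\ell_j)$. Then $D_j\to\infty$.

Let $\phi_0\in Z_m$, with corresponding time $t$. In what follows $C$ is independent of $j$ and of $\phi_0$. Lemma \ref{cosine} gives
\begin{align*}
d(\phi_t,\ell_j)^2\geq D_j^2-C.
\end{align*}
By \eqref{slope} at the point $0$, we have $\nu(\phi_t)\geq-m\sqrt{\CC(0)}$. Since $\nu(\ell_j)$ is bounded and $t\leq m$, Theorem \ref{mmprops}(3) gives
\begin{align*}
d(\phi_t,\ell_j)^2\leq d(\phi_0,\ell_j)^2+C,
\end{align*}
which is trivially true if $t=0$. Hence $d(\phi_0,\ell_j)^2\geq D_j^2-2C$ for all $\phi_0\in Z_m$, and so for all $\phi_0$ in the closure of $Z_m$.

We apply this to the point at distance $\delta$ from $\psi$ on the geodesic joining $\psi$ to $\ell_j$. The result is $(D_j-\delta)^2\geq D_j^2-2C$, which is false for large $j$.
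\end{proof}

\begin{rmk} If $\phi_0$ is as in Theorem \ref{failthm}, then so is $\phi_1$, by the semigroup property. Thus the failure of regularity also occurs for initial data of finite $K$-energy and finite Calabi energy.
\end{rmk}

\section{Conclusion}

Two questions remain. The first is whether $\Sigma$ is always empty on surfaces. By Theorem \ref{regthm}, this is now equivalent to Conjecture \ref{existconj} for $n=2$, since every minimizing movement is smooth at arbitrarily small positive times. At a first singular time $T$ of a smooth solution, the Sobolev constants must be unbounded \cite{LWZ2}. By Theorem \ref{holder}, the Calabi energy of the minimizing movement must also fail to be H\"older continuous at $T$, for every exponent. We have not been able to exclude this behavior.

The second is whether, for $n\geq3$, a minimizing movement with \emph{smooth} initial data in a cscK class becomes smooth for large time. Theorem \ref{failthm} shows that a proof would have to use more about the initial data than finiteness of its $K$-energy and Calabi energy.

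\end{document}
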